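\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\defit}[1]{\textsf{#1}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{\mathsf v}

\title{Cobham's theorem for polynomial and rational automata}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11B85; Secondary 14E07, 37P55, 68Q45}
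\keywords{Cobham's theorem, polynomial automata, polynomial recursive sequences, divide-and-conquer recurrences, regularization of birational maps}

\begin{document}

\begin{abstract}
We prove a nonlinear form of Cobham's theorem in characteristic $0$.
If a sequence is computed by polynomial automata from the digits of its index in two multiplicatively independent bases, then it is polynomial recursive, and the same holds with rational maps in place of polynomial ones.
Along residue classes, such a sequence is eventually given by a function evaluated on an orbit of an automorphism of an algebraic variety.
The theorems of Cobham on automatic sequences and of Bell on regular sequences are special cases, and neither is used in the proof.
We also deduce that $n!$ satisfies no rational divide-and-conquer recurrence in any base.
\end{abstract}

\maketitle

\section{Introduction}

A sequence $f$ is \defit{$k$-automatic}, for an integer $k \ge 2$, if a finite automaton can read off $f(n)$ from the base-$k$ digits of $n$.
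This property depends strongly on $k$.
Recall that $k$,~$l \ge 2$ are \defit{multiplicatively independent} if $k^a \ne l^b$ for all $a$,~$b \ge 1$.

\begin{theorem}[{\cite{Cob69}}] \label{t:cobham}
Let $k$,~$l \ge 2$ be multiplicatively independent.
A sequence that is $k$-automatic and $l$-automatic is eventually periodic.
\end{theorem}

Replacing the finite set of states by a vector space, and the transitions by linear maps, gives the $k$-regular sequences of Allouche and Shallit \cite{AS92}.
For these, Bell proved the following.

\begin{theorem}[{\cite{Bel05}}] \label{t:bell}
Let $k$,~$l \ge 2$ be multiplicatively independent.
A sequence over a field that is $k$-regular and $l$-regular is a linear recurrence sequence \textup(LRS\textup).
\end{theorem}

In characteristic $0$, Adamczewski and Bell extended Theorem~\ref{t:bell} to solutions of linear Mahler equations \cite{AB17}, and Sch\"afke and Singer gave a second proof of that result \cite{SS19}.
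Over finite alphabets, Durand extended Theorem~\ref{t:cobham} to substitutions of non-constant length \cite{Dur11}.
Each of these results relies on finiteness or on linearity.
We consider automata that have neither property.

\begin{definition} \label{d:recursive}
Let $K$ be a field and $k \ge 2$.
A sequence $f \colon \N \to K$ is \defit{rationally $k$-recursive} if it is an entry of a sequence $v \colon \N \to K^d$ such that
\begin{equation} \label{eq:rec}
v(kn+r) = \Phi_r\big(v(n)\big) \qquad\text{for $0 \le r < k$ and all large $n$,}
\end{equation}
where $\Phi_0$, \dots,~$\Phi_{k-1} \in K(Z_1,\dots,Z_d)^d$ are rational maps that are defined at $v(n)$ for all large $n$.
It is \defit{rationally $1$-recursive} if the same holds with \eqref{eq:rec} replaced by
\begin{equation} \label{eq:rec1}
v(n+1) = \Phi\big(v(n)\big) \qquad\text{for all large $n$.}
\end{equation}
We say \defit{polynomially}, or \defit{linearly}, in place of rationally if the maps can be chosen to be polynomial, or linear.
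\end{definition}

The linearly $k$-recursive sequences are the $k$-regular sequences if $k \ge 2$, and the LRS if $k=1$.
For $k \ge 2$, a polynomial system \eqref{eq:rec} is a polynomial automaton in the sense of Benedikt, Duff, Sharad, and Worrell \cite{BDSW17}, with the transition of the most significant digit applied first.
For $k=1$ one obtains the polynomial recursive sequences of \cite{CMPPS20} and the rational recursive sequences of \cite{CDMP23}; their geometric counterparts are the dynamical sequences studied in \cite{BS26}.

In this language, Theorem~\ref{t:bell} says that linear recurrences in two independent bases force a linear recurrence in base $1$.
One is led to ask whether the same is true for polynomial and for rational recurrences; we know of no earlier result in either case.
There are now many more sequences to account for.
For instance, the sequence $2^{n^2}$ is polynomially $k$-recursive for every $k$, with $v(n)=(2^{n^2},2^n)$.
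If $P$ is a non-torsion point on an elliptic curve, then the abscissa of $nP$ is rationally $k$-recursive for every $k$.
Neither sequence is an LRS.
Our main result answers the question affirmatively, with a more precise conclusion.

\begin{theorem} \label{t:main}
Let $K$ be a field of characteristic $0$ and let $k \ge 2$.
Let $l \ge 2$ be multiplicatively independent of $k$, or let $l=1$.
Suppose that $f \colon \N \to K$ is rationally $k$-recursive and rationally $l$-recursive.
Then there exist an integer $N \ge 1$, a smooth irreducible quasi-projective variety $U$ over $\overline K$, an automorphism $\sigma$ of $U$, a point $y \in U(\overline K)$ with Zariski dense forward orbit, and rational functions $\phi_0$, \dots,~$\phi_{N-1}$ on $U$ such that
\begin{equation} \label{eq:main}
f(Nn+a) = \phi_a\big(\sigma^n(y)\big) \qquad\text{for $0 \le a < N$ and all large $n$.}
\end{equation}
Moreover, the following hold.
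\begin{enumerate}
\item The sequence $f$ is rationally $1$-recursive.
\item If $f$ is polynomially $k$-recursive, then the $\phi_a$ can be taken to be regular on $U$, and $f$ is polynomially $1$-recursive.
\item If $f$ is $k$-regular, then $f$ is an LRS.
\end{enumerate}
\end{theorem}

In (2) and (3), the recurrence in base $l$ is still allowed to be rational.
Statement~(3) therefore strengthens Theorem~\ref{t:bell} in characteristic $0$.
Theorem~\ref{t:cobham} is the finitely valued case of the next statement.

\begin{corollary} \label{c:values}
Let $f$ and $N$ be as in Theorem~\ref{t:main}.
Each sequence $n \mapsto f(Nn+a)$ is eventually constant or takes every value only finitely often.
\end{corollary}

For example, the sum of the binary digits of $n$ and Stern's diatomic sequence are $2$-regular, and both take the value $1$ exactly at the powers of $2$.
So no polynomial or rational automaton computes them from the ternary digits of $n$.

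For $l=1$, statement~(1) is trivial, but \eqref{eq:main} is not, because $\sigma$ is an automorphism and not merely a birational map.
This gives an obstruction that involves only one base $k \ge 2$.

\begin{corollary} \label{c:factorial}
Let $f$ be a sequence of nonzero integers as in Theorem~\ref{t:main}.
For all but finitely many primes $p$, there is an infinite arithmetic progression on which $p \nmid f(n)$.
In particular, over a field of characteristic $0$, neither $n!$ nor $\binom{2n}{n}$ is rationally $k$-recursive for any $k \ge 2$.
\end{corollary}

A recurrence \eqref{eq:rec} computes $f(n)$ in $O(\log n)$ arithmetic operations.
Whether nonzero multiples of $n!$ can be computed in $(\log n)^{O(1)}$ operations is a problem of Shub and Smale \cite{SS95}.
Corollary~\ref{c:factorial} rules out doubling formulas for $n!$ with any number of auxiliary sequences, but it says nothing about general straight-line programs.

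The proof has three steps.
In Section~\ref{sec:irreducible} we replace each state of the automaton by the ideal of algebraic relations that it satisfies.
This yields a substitution on a countable alphabet, and we show that a part of it is periodic.
The comparison of the two bases adapts ideas from the proofs of Cobham's theorem by Hansel \cite{Han82} and Krebs \cite{Kre21}; for Cobham's theorem in a setting where sets of density zero are neglected, compare \cite{Kon23}.
Hilbert's basis theorem takes the place of the finiteness of the state set, as it does in \cite{BDSW17}.

In Section~\ref{sec:field} we show that the shifts of $f$ lie in a finitely generated field on which a power of the shift acts as an automorphism.
Here a sublinear bound on periods is played against B\'ezout's inequality.

The resulting birational map is semiconjugate to its own $k$-th iterate.
In Section~\ref{sec:regularization} we prove that every such map is an automorphism of a suitable model.
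The steps are combined in Section~\ref{sec:finish}.

\smallskip
\noindent\textbf{Notation.}
We write $\N=\{1,2,\dots\}$, and $k$ and $l$ are always as in Theorem~\ref{t:main}.
In Sections~\ref{sec:prelim}--\ref{sec:regularization}, the field $K$ is \emph{countable and algebraically closed} of characteristic $0$; the general case is reduced to this one in Section~\ref{sec:finish}.
Tuples are finite.
A word has \defit{period} $p \ge 1$ if any two of its letters at distance $p$ agree.

\section{Preliminaries} \label{sec:prelim}

\subsection{Recursive germs}

Let $\cS$ be the $K$-algebra of \defit{germs}, that is, of sequences $\N \to K$ modulo those that are eventually zero.
The properties in Definition~\ref{d:recursive} depend only on the germ.
For $g \in \cS$, $q \ge 1$, and $a \ge 0$, we write $g(qn+a)$ for the germ of $n \mapsto g(qn+a)$.
For a tuple $g \in \cS^d$, let
\[
I(g) = \{\, P \in K[Z_1,\dots,Z_d] : P(g)=0 \text{ in } \cS \,\}.
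\]
A tuple $v$ that satisfies \eqref{eq:rec} in base $m \ge 2$, or \eqref{eq:rec1} if $m=1$, is called an \defit{$m$-state}.

If $v$ is an $m$-state with $m \ge 2$, then we can iterate \eqref{eq:rec}.
This gives $n_0$ and $\Delta \ge 1$ such that, for all $e \ge 0$ and $0 \le r < m^e$,
\begin{equation} \label{eq:iterate}
v(m^e n+r) = \frac{A_{e,r}(v(n))}{B_{e,r}(v(n))} \quad\text{and}\quad B_{e,r}(v(n)) \ne 0 \qquad\text{for all } n \ge n_0.
\end{equation}
Here $A_{e,r}$ is a tuple of polynomials, $B_{e,r}$ is a polynomial, and all degrees are at most $\Delta^e$.
In particular, an $m$-state is also an $m^e$-state for $e \ge 1$.

\begin{lemma} \label{l:closure}
Let $m \ge 1$.
The rationally $m$-recursive germs form a $K$-subalgebra of $\cS$.
It contains the periodic germs and is stable under $g \mapsto g(qn+a)$.
Any finitely many of its elements are entries of a single $m$-state.
\end{lemma}

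\begin{proof}
States can be concatenated, and a polynomial in the entries of a state can be adjoined as a new entry.
The indicator functions of the residue classes modulo $q$ form a state.
If $v$ is a $1$-state, then so is $v(qn+a)$.
If $v$ is an $m$-state with $m \ge 2$ and $J=\max\{q,a\}$, then $(v(qn+j))_{0 \le j \le J}$ is an $m$-state.
Indeed, for $0 \le r<m$ we have $q(mn+r)+j = m(qn+t)+s$ with $0 \le t \le J$ and $0 \le s<m$.
\end{proof}

We denote by $\cR$ the algebra of germs that are both rationally $k$-recursive and rationally $l$-recursive.

\subsection{Ultrafilters and types}

Let $\Omega = \beta\N \setminus \N$ be the compact space of non-principal ultrafilters on $\N$.
For $x \in \Omega$, the germs whose zero set belongs to $x$ form a maximal ideal $\fm_x$ of $\cS$, and every prime ideal of $\cS$ is of this form.
We write $g(x)$ for the image of $g$ in the field $K_x=\cS/\fm_x$.

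The maps $n \mapsto qn+a$ extend to $\Omega$.
Every $x \in \Omega$ can be written uniquely as $qx'+r$ with $x' \in \Omega$ and $0 \le r<q$, and we put $\lfloor x/q \rfloor = x'$ and $x \bmod q=r$.
We identify $K_{qx+a}$ with $K_x$, so that $g(qx+a)$ is the value of the germ $g(qn+a)$ at $x$.

The \defit{type} of a tuple in a field extension of $K$ is the prime ideal of polynomials over $K$ that vanish on it.
For a tuple $g$ of germs, let $\tau_g(x)$ be the type of $g(x)$.
The ideals $\tau_g(x)$ with $x \in \Omega$ are the \defit{types of $g$}.
They contain $I(g)$.
Every minimal prime over $I(g)$ is a type of $g$, since minimal primes of a subring are contractions of primes.
As $K$ is countable, so is the set of types of $g$.
Each fiber of $\tau_g$ is an intersection of clopen sets, and hence closed.

Fix a weak-$*$ limit point $\mu$, as $M \to \infty$, of the measures $(\log M)^{-1}\sum_{n \le M} n^{-1}\delta_n$ on $\beta\N$.
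It is a Radon probability measure on $\Omega$, and
\begin{equation} \label{eq:measure}
\mu(qE+a) = \mu(E)/q \qquad\text{for all Borel sets $E \subseteq \Omega$, all $q \ge 1$, and all $a \ge 0$.}
\end{equation}
For clopen $E$ this is the usual scaling property of logarithmic density.
The general case follows because a Radon measure on $\Omega$ is determined by its values on clopen sets.

\subsection{Closed tuples}

The auxiliary entries of a $k$-state need not be rationally $l$-recursive.
We therefore need a substitute for states that stays inside $\cR$.

\begin{definition}
Let $m \ge 2$.
A tuple $w$ of germs is \defit{$m$-closed} if, for every type $\alpha$ of $w$ and every $0 \le r<m$, there is a tuple $R$ of rational functions with denominators outside $\alpha$ such that
\[
w(mx+r)=R\big(w(x)\big) \qquad\text{for all $x \in \Omega$ with $\tau_w(x)=\alpha$.}
\]
\end{definition}

Every $m$-state is $m$-closed, and every $m$-closed tuple is $m^e$-closed for $e \ge 1$.

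\begin{lemma} \label{l:closed}
Let $m \in \{k,l\}$ with $m \ge 2$, and let $g$ be a tuple in $\cR$.
For sufficiently large $e_0$, the tuple $w$ consisting of all $g(m^e n+r)$ with $0 \le e \le e_0$ and $0 \le r<m^e$ is an $m$-closed tuple in $\cR$.
\end{lemma}

\begin{proof}
The entries of $w$ lie in $\cR$ by Lemma~\ref{l:closure}.
Let $v$ be an $m$-state containing $g$, and let $A'_{e,r}$ be the part of $A_{e,r}$ in \eqref{eq:iterate} that corresponds to $g$.
Consider the ideal generated by the entries of all the tuples
\[
A'_{e,r}(Z)B_{e,r}(Z') - A'_{e,r}(Z')B_{e,r}(Z).
\]
If $e_0$ is large, then the tuples with $e \le e_0$ suffice to generate it.

Let $x$,~$x' \in \Omega$.
Suppose that $\iota$ and $\iota'$ are $K$-embeddings of $K(v(x))$ and $K(v(x'))$ into a common field, with $\iota w(x)=\iota' w(x')$.
Then $(\iota v(x),\iota' v(x'))$ is a zero of the chosen generators, and so of the entire ideal.
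Therefore
\begin{equation} \label{eq:iota}
\iota w(mx+r)=\iota' w(mx'+r) \qquad\text{for } 0 \le r<m.
\end{equation}
Taking $x'=x$, we see that $w(mx+r)$ is fixed by every automorphism of $\overline{K(v(x))}$ over $K(w(x))$.
In characteristic $0$ this means $w(mx+r)=R(w(x))$ for a tuple $R$ of rational functions with denominators outside $\tau_w(x)$.
Embeddings $\iota$ and $\iota'$ as above exist whenever $\tau_w(x')=\tau_w(x)$, and then \eqref{eq:iota} shows $w(mx'+r)=R(w(x'))$.
\end{proof}

\subsection{Results from algebraic geometry}

Apart from standard facts, we use the following three theorems.

\begin{theorem}[{\cite{BGT10}}] \label{t:dml}
Let $\sigma$ be an automorphism of an irreducible quasi-projective variety $U$ over $K$, and let $y \in U(K)$ have a Zariski dense forward orbit.
If $Y \subsetneq U$ is closed, then $\sigma^n(y) \in Y$ for only finitely many $n \ge 0$.
\end{theorem}

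This is a case of the dynamical Mordell--Lang theorem for \'etale maps.
It is proved over $\mathbb C$, into which $K$ embeds.

\begin{theorem}[{\cite{Ben13}}] \label{t:benoist}
A normal variety over $K$ has only finitely many maximal quasi-projective open subsets.
\end{theorem}

\begin{theorem}[{\cite[Lemme 1.5]{Jou73}}] \label{t:jouanolou}
For every quasi-projective variety $U$ there is a torsor $\widetilde U \to U$ under a vector bundle such that $\widetilde U$ is affine.
\end{theorem}

\section{Irreducibility along arithmetic progressions} \label{sec:irreducible}

This section is devoted to the following proposition.
For a sequence with finitely many values, it is already Cobham's theorem.

\begin{proposition} \label{p:prime}
For every tuple $g$ in $\cR$ there exist $p \ge 1$ and prime ideals $\fp_a(g)$, for $a \ge 0$, that depend only on $a$ modulo $p$, such that
\[
I\big(g(qn+a)\big) = \fp_a(g) \qquad\text{whenever } p \mid q.
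\]
If $l=1$, then a single $p$ works for all the tuples $(g(n),\dots,g(n+H))$ with $H \ge 0$.
\end{proposition}

The case $l=1$ is easy and is left to the end of the section.
Until then we assume $l \ge 2$.

\subsection{A vanishing criterion}

The first lemma lets us test identities in $\cR$ on the descendants of one ultrafilter.
It plays the role of the syndeticity step in Hansel's proof \cite{Han82}.

\begin{lemma} \label{l:vanishing}
Let $b \in \cR$, let $x \in \Omega$, and let $\kappa \ge 2$ be a power of $k$.
If $b(\kappa^e x+r)=0$ for all $e \ge 0$ and $0 \le r<\kappa^e$, then $b=0$.
\end{lemma}

\begin{proof}
Let $v$ be a $\kappa$-state with first entry $b$.
The first entries of the tuples $A_{e,r}$ in \eqref{eq:iterate} all vanish at $v(x)$, and the ideal they generate is finitely generated.
Hence they all vanish at $v(u)$ for some integer $u \ge n_0$.
Thus
\begin{equation} \label{eq:gaps}
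b(n)=0 \qquad\text{whenever } u\kappa^e \le n<(u+1)\kappa^e \text{ for some } e \ge 0.
\end{equation}

Suppose $b \ne 0$.
Let $v'$ be an $l$-state with first entry $b$ and with maps $\Psi_0$, \dots,~$\Psi_{l-1}$.
Each $\Psi_r$ is a morphism on an open subset of $\Spec K[Z]$ containing all types of $v'$, and it sends $\tau_{v'}(z)$ to $\tau_{v'}(lz+r)$.
In particular it preserves inclusions between types.

Let $\eta$ be a minimal prime over $I(v')$.
Then $\eta=\tau_{v'}(lz+r)$ for some $z$ and $r$.
If $\eta' \subseteq \tau_{v'}(z)$ is a minimal prime over $I(v')$, then $\Psi_r(\eta')$ is a type contained in $\eta$, and so it equals $\eta$.
Thus each of the finitely many minimal primes is the image of a minimal prime under some $\Psi_r$.

Since $I(v')$ is radical and $b \ne 0$, there is a minimal prime $\eta$ that does not contain $Z_1$.
Going backwards from $\eta$ until a repetition occurs, we find a type $\eta_0$ and two words $s$ and $s'$ of base-$l$ digits, of lengths $c \ge 1$ and $c' \ge 0$, such that $s$ leads from $\eta_0$ to $\eta_0$ and $s'$ leads from $\eta_0$ to $\eta$.
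Let $m_i(n)$ be the integer obtained by appending $s^i s'$ to the base-$l$ expansion of $n$.
If $\tau_{v'}(x_0)=\eta_0$, then for each $i$ the set of $n$ with $b(m_i(n)) \ne 0$ belongs to $x_0$.
So, for every $J$, there are infinitely many $n$ such that $b(m_i(n)) \ne 0$ for all $0 \le i \le J$.
Also
\[
0 \le \log m_i(n) - \big(\log n + (ci+c')\log l\big) \le 1/n.
\]

Let $\varepsilon=\frac13\log(1+1/u)$.
As $\log l/\log\kappa$ is irrational, we can choose $J$ such that the numbers $ci\log l$ with $0 \le i \le J$ meet every interval of length $\varepsilon$ modulo $\log \kappa$.
Take $n>\max\{u,1/\varepsilon\}$ as above.
Then there are $i \le J$ and $e \in \Z$ with $0 \le \log m_i(n)-\log(u\kappa^e) \le 2\varepsilon$.
Hence $u\kappa^e \le m_i(n)<(u+1)\kappa^e$, and $e \ge 0$ because $m_i(n)>u$.
This contradicts \eqref{eq:gaps}.
\end{proof}

\subsection{Periodicity of types}

Let $w$ be a $k$-closed tuple in $\cR$, and write $\tau=\tau_w$.
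Then $\tau(kx+r)$ depends only on $\tau(x)$ and $r$.
So there is a substitution $\theta$ of constant length $k$, on the countable alphabet of types of $w$, such that
\[
\theta^e\big(\tau(x)\big) = \tau(k^e x)\,\tau(k^e x+1)\cdots\tau(k^e x+k^e-1) \qquad\text{for all } e \ge 0.
\]
Consider the Markov chain that moves from a type $\alpha$ to the letter at a uniformly random position of $\theta(\alpha)$.
By \eqref{eq:measure}, the law of $\tau$ under $\mu$ is a stationary probability distribution of this chain.
Consequently, every type $\alpha$ with $\mu(\tau^{-1}(\alpha))>0$ is recurrent.
In particular, if $\beta$ occurs in some $\theta^e(\alpha)$, then $\alpha$ occurs in some $\theta^{e'}(\beta)$.

The next lemma is an averaged form of Krebs's construction of local periods \cite{Kre21}.

\begin{lemma} \label{l:small-period}
There is a recurrent type $\alpha$ with the following property: for every $\varepsilon>0$, some $\theta^a(\alpha)$ has a period that is at most $\varepsilon k^a$.
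\end{lemma}

\begin{proof}
Let $v'$ be an $l$-state containing $w$, and write $\tau'=\tau_{v'}$.
For $0 \le s<l^b$, the type $\tau(l^b z+s)$ depends only on $b$, $s$, and $\tau'(z)$.
Choose a finite set $F$ of recurrent types of $w$ and a finite set $F'$ of types of $v'$ such that $\tau^{-1}(F)$ and $\tau'^{-1}(F')$ have measure at least $9/10$.
Put $T=2|F||F'|$.
Let $e_0$ be such that, for every $\alpha \in F$ and every letter $\beta$ of $\theta^6(\alpha)$, the letter $\alpha$ occurs in $\theta^e(\beta)$ for some $e \le e_0$.

Let $0<\eta<1/(10T)$.
By multiplicative independence, there are $\kappa=k^a$ and $\lambda=l^b$ with $1<\kappa/\lambda<1+\eta$ and $a \ge 6+e_0$.
Call $x \in \Omega$ \emph{good} if
\[
\tau(\lfloor x/\kappa\rfloor) \in F, \qquad \tau'(\lfloor x/\lambda\rfloor) \in F', \qquad x \bmod \kappa<\tfrac{9}{10}\kappa, \qquad x \bmod \lambda<\tfrac{9}{10}\lambda.
\]
By \eqref{eq:measure}, the good points have measure at least $6/10$.
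Since $\mu$ is translation invariant, there is a progression $z$, $z+\kappa$, \dots,~$z+(T-1)\kappa$ containing more than $|F||F'|$ good points.
Two of them, say $x$ and $x'=x+t\kappa$ with $0<t<T$, satisfy
\[
\tau(\lfloor x/\kappa\rfloor)=\tau(\lfloor x'/\kappa\rfloor) \qquad\text{and}\qquad \tau'(\lfloor x/\lambda\rfloor)=\tau'(\lfloor x'/\lambda\rfloor).
\]
Let $\alpha \in F$ be the first of these types, and let $\pi=t(\kappa-\lambda)$.
Then $0<\pi<T\eta\lambda<\lambda/10$, so
\[
x' \bmod \kappa = x \bmod \kappa \qquad\text{and}\qquad x' \bmod \lambda=(x \bmod \lambda)+\pi.
\]
Adding $j \le \lambda/10$ to a good point changes neither of its two quotients.
Using first base $\kappa$ and then base $\lambda$, we obtain
\[
\tau(x+j)=\tau(x'+j)=\tau(x+\pi+j) \qquad\text{for } 0 \le j \le \lambda/10.
\]

Thus $\theta^a(\alpha)$ has a factor of period $\pi$ and of length greater than $\lambda/10>2k^{a-6}$.
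This factor contains $\theta^{a-6}(\beta)$ for some letter $\beta$ of $\theta^6(\alpha)$.
It therefore contains $\theta^{a'}(\alpha)$ for some $a' \ge a-6-e_0$, and this word has the period $\pi<T\eta k^{6+e_0}k^{a'}$.
Now let $\eta \to 0$; as $F$ is finite, one $\alpha$ arises for arbitrarily small $\eta$.
\end{proof}

Fix $\alpha$ as in Lemma~\ref{l:small-period}.
Since $\alpha$ is recurrent, it occurs in $\theta^c(\alpha)$ for some $c \ge 1$.

\begin{lemma} \label{l:fixed-period}
There exist $a$,~$p \ge 1$ such that $\theta^{a+cj}(\alpha)$ has period $p$ for all $j \ge 0$.
\end{lemma}

\begin{proof}
For $e \ge 1$, let $\Lambda_e$ be the set of factors of length $2$ of $\theta^e(\alpha)$.
Then $\Lambda_{e+1}$ is the set of factors of length $2$ of the words in $\theta(\Lambda_e)$.
By Lemma~\ref{l:small-period}, there is an $a_0 \ge 1$ such that $\theta^{a_0+c}(\alpha)$ has a period smaller than $k^{a_0}$.
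Its factor $\theta^{a_0}(\alpha)$ is longer than this period, so $\Lambda_{a_0}=\Lambda_{a_0+c}$.
It follows that $\Lambda_{a_0+cj}=\Lambda_{a_0}$ for all $j \ge 0$.

By Lemma~\ref{l:small-period} again, some $\theta^a(\alpha)$ has a period $p \le k^{a-a_0}$; necessarily $a \ge a_0$.
All words in $\theta^{a-a_0}(\Lambda_{a_0})$ are factors of $\theta^a(\alpha)$, and so have period $p$.
Any two positions at distance $p$ in $\theta^{a+cj}(\alpha)=\theta^{a-a_0}(\theta^{a_0+cj}(\alpha))$ lie in an occurrence of one of these words.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:prime}]
\emph{Case 1: $l \ge 2$.}
The claim passes to subtuples, so by Lemma~\ref{l:closed} we may assume that $g=w$ is $k$-closed.
Let $\alpha$, $c$, $a$, and $p$ be as above, and let $\tau(x_0)=\alpha$.
The words $\theta^{a+cj}(\alpha)$ are factors of one another and have period $p$, so altogether they involve at most $p$ letters.
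Hence two of the points $k^{a+cj}x_0$ have the same type and the same residue modulo $p$.
In other words, there are $x=k^{a+cj}x_0$ and $\kappa=k^m$, with $m \ge 1$ a multiple of $c$, such that
\[
\tau(\kappa x)=\tau(x) \qquad\text{and}\qquad \kappa x \bmod p= x \bmod p.
\]
The words $\theta^{me}(\tau(x))$ are then prefixes of one another.
They are also prefixes of the words $\theta^{a+cj+me}(\alpha)$, and so have period $p$.
Thus $\tau(\kappa^e x+r)$, for $0 \le r<\kappa^e$, depends only on $r$ modulo $p$.
Since $\kappa^e x+r$ and $x+r$ have the same residue modulo $p$, there are primes $\fp_s$, indexed by $s \in \Z/p\Z$, such that
\begin{equation} \label{eq:descendants}
\tau(z)=\fp_{z \bmod p} \qquad\text{for all $z=\kappa^e x+r$ with $e \ge 0$ and $0 \le r<\kappa^e$.}
\end{equation}

Let $p \mid q$ and $s \ge 0$.
Some $z$ in \eqref{eq:descendants} is congruent to $s$ modulo $q$, and so $I(w(qn+s)) \subseteq \fp_s$.
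Conversely, let $P \in \fp_s$, and let $b \in \cR$ be the product of $P(w)$ with the indicator function of $s+p\Z$.
Then $b$ vanishes at every $z$ in \eqref{eq:descendants}.
Lemma~\ref{l:vanishing} gives $b=0$, whence $P \in I(w(qn+s))$.

\smallskip
\emph{Case 2: $l=1$.}
Let $v$ be a $1$-state containing $g$, with map $\Phi$, and let $Y$ be the zero set of $I(v)$.
Every sufficiently late tail of $v$ is a dense subset of $Y$.
So $\Phi$ restricts to a dominant rational self-map of $Y$, and it permutes the irreducible components.
The points $v(n)$ eventually run through one cycle of this permutation, of length $p$ say.
By density, this cycle consists of all the components, and the points $v(pn)$ are dense in one of them.
Thus $K[v(pn)]$ is a domain.

Each $v(pn+j)$ with $j \ge 0$ is a tuple of rational functions of $v(pn)$ whose denominators are units of $\cS$.
Hence $K[v(pn+j) : j \ge 0]$ is a domain as well, and it is stable under $n \mapsto n+1$.
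If one of its elements vanishes on an infinite arithmetic progression, then a product of shifts of that element is zero, and so the element is zero.
The claim follows for all tuples of shifts of $g$.
\end{proof}

\section{The field generated by the shifts} \label{sec:field}

We next use Proposition~\ref{p:prime} to attach a difference field to a sequence $f \in \cR$.
The set
\[
\fP=\{\, b \in \cR : b(qn)=0 \text{ in $\cS$ for some } q \ge 1 \,\}
\]
is a prime ideal of $\cR$ by that proposition.
Choose $\xi \in \Omega$ such that $\fm_\xi$ is disjoint from the multiplicative set $\cR \setminus \fP$.
Each element of $\fP$ is annihilated by the indicator function of some $q\Z$, which is not in $\fP$.
Therefore $\fm_\xi \cap \cR=\fP$.
Proposition~\ref{p:prime} now gives
\begin{equation} \label{eq:generic}
\tau_g(q\xi+a)=\fp_a(g) \qquad\text{for all tuples $g$ in $\cR$, all $q \ge 1$, and all $a \ge 0$.}
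\end{equation}
In particular, the rule $b(\xi) \mapsto b(k\xi)$ defines a $K$-endomorphism $D$ of the fraction field of $\cR/\fP$, which we view inside $K_\xi$.

Let $w$ be the $k$-closed tuple that Lemma~\ref{l:closed} attaches to $f$, with $f$ as its first entry.
Put
\[
w_j=w(\xi+j) \qquad\text{and}\qquad L=K(w_j : j \ge 0) \subseteq K_\xi.
\]
Note that $D^e w_j=w(k^e\xi+j)$.

\begin{proposition} \label{p:field}
There exist integers $H \ge N \ge 1$ with the following properties.
\begin{enumerate}
\item We have $L=K(w_0,\dots,w_H)$, and $L$ has a $K$-automorphism $S$ with $Sw_j=w_{j+N}$ for all $j \ge 0$.
\item The tuples $w_j$ with $j \ge 0$ satisfy exactly the same polynomial relations over $K$ as the germs $w(Nn+j)$.
\item We have $D(L) \subseteq L$ and $SD=DS^k$ on $L$.
\end{enumerate}
\end{proposition}

The proof rests on two estimates.
Let $t_H(a)$ be the type of $(w_a,\dots,w_{a+H})$.
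By \eqref{eq:generic}, it is a periodic function of $a \ge 0$.
Let $N_H$ be its least period.

\begin{lemma} \label{l:sublinear}
There is a $\gamma<1$ such that $N_H=O(H^\gamma)$.
\end{lemma}

\begin{proof}
If $l=1$, then $N_H$ is bounded by Proposition~\ref{p:prime}.
Suppose $l \ge 2$, and let $m \in \{k,l\}$.
Let $w'$ be an $m$-closed tuple in $\cR$ containing $w$.
The type of $(w'(\xi+a'),w'(\xi+a'+1))$ is periodic in $a'$, with period $p_m$ say.

Let $e_m$ be minimal with $m^{e_m} \ge H$, and write $a=m^{e_m}a'+r$ with $0 \le r<m^{e_m}$.
By \eqref{eq:generic}, the ideal $t_H(a)$ is also the type of
\[
\big(w(m^{e_m}(\xi+a')+r+j)\big)_{0 \le j \le H}.
\]
As $r+H<2m^{e_m}$ and $w'$ is $m$-closed, this type depends only on $r$ and on the type of $(w'(\xi+a'),w'(\xi+a'+1))$.
Hence $N_H \mid p_m m^{e_m}$.

Using both values of $m$, we get $N_H \le p_k p_l\gcd(k^{e_k},l^{e_l})$.
Since $e_m \le 1+\log H/\log m$, this greatest common divisor is at most $kl H^\gamma$, where
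\[
\gamma=\sum_{p \text{ prime}} \min\Big\{\frac{\val_p(k)\log p}{\log k},\ \frac{\val_p(l)\log p}{\log l}\Big\}
\]
and $\val_p$ is the $p$-adic valuation.
Each of the two expressions in the minimum sums to $1$ over all $p$.
They differ for some $p$, because $k$ and $l$ are multiplicatively independent.
Thus $\gamma<1$.
\end{proof}

\begin{lemma} \label{l:chains}
Let $e \ge 1$.
A strictly increasing chain of fields, each generated over $K$ by some of the tuples $w_0$, \dots,~$w_{k^e-1}$, has length $O(e)$.
\end{lemma}

\begin{proof}
Let $v$ be a $k$-state containing $w$.
Let $M=K(v(\xi))$, let $V$ be the affine variety with generic point $v(\xi)$, and let $s=\dim V$.
Apply $D^e$ to the chain.
By \eqref{eq:iterate}, this gives a chain of subfields of $M$ whose generators are quotients of polynomials of degree at most $\Delta^e$ in $v(\xi)$.

Let $F \subseteq F'$ be two of these subfields with the same transcendence degree over $K$.
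Choose a transcendence basis $t$ of $F$ among its generators, and extend it by entries $t'$ of $v(\xi)$ to a transcendence basis of $M$.
Then $t'$ is algebraically independent over $F'$, and
\[
[F':F] \le [F':K(t)]=[F'(t'):K(t,t')] \le [M:K(t,t')] \le \deg(V)\,\Delta^{es}.
\]
The last step is B\'ezout's inequality: the points of a general fiber of $(t,t')\colon V \dashrightarrow \mathbb A^s$ are isolated points of the intersection of $V$ with $s$ hypersurfaces of degree at most $\Delta^e$.
Every proper finite extension has degree at least $2$.
So the chain has $O(e)$ members of each of the at most $s+1$ possible transcendence degrees.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:field}]
(1)
Let $H=k^e-1$ and $N=N_H$.
By Lemma~\ref{l:chains}, each of the conditions
\begin{equation} \label{eq:determined}
w_j \in K(w_0,\dots,w_{j-1}) \qquad\text{and}\qquad w_j \in K(w_{j+1},\dots,w_H)
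\end{equation}
fails for only $O(e)$ indices $0<j<H$.
On the other hand, $H/N$ grows exponentially in $e$ by Lemma~\ref{l:sublinear}.
We can therefore fix $e$ such that every residue class modulo $N$ contains an index $0<j<H$ satisfying both conditions.
Choose one such index in each class.

Let $i>H$, and let $j$ be the chosen index congruent to $i$.
Since $t_H(i-j)=t_H(0)$, the first condition in \eqref{eq:determined} yields
\begin{equation} \label{eq:forward}
w_i=\Psi_j(w_{i-j},\dots,w_{i-1}),
\end{equation}
where the rational map $\Psi_j$ depends only on $j$ and its denominators do not vanish at the given point.
Hence $L=K(w_0,\dots,w_H)$.
As $t_H(N)=t_H(0)$, there is a $K$-endomorphism $S$ of $L$ with $Sw_i=w_{i+N}$ for $i \le H$.
By \eqref{eq:forward} and induction, this holds for all $i \ge 0$.

If $i \ge 0$ is congruent to the chosen index $j$, then $t_H(i)=t_H(j)$, and the second condition in \eqref{eq:determined} yields $w_i \in K(w_{i+1},\dots,w_{i+H})$.
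Since $S(L)$ contains $w_i$ for all $i \ge N$, it thus contains all $w_i$.
So $S$ is surjective.

\smallskip
(2)
Let $J \ge 0$ and $g=(w(n),\dots,w(n+J))$.
Splitting the multiples of $N$ into residue classes, and using Proposition~\ref{p:prime} and \eqref{eq:generic}, we find $I(g(Nn))=\bigcap_{i \ge 0} t_J(Ni)$.
All these ideals equal $t_J(0)$ by (1).

\smallskip
(3)
Let $j \ge 0$ and $0 \le r<k$.
Because $w$ is $k$-closed, we have $Dw_{kj+r}=w(k(\xi+j)+r)=R(w_j)$, where $R$ depends only on $r$ and on the type of $w_j$.
So $D(L) \subseteq L$.
As $w_{j+N}$ has the same type as $w_j$,
\[
SDw_{kj+r}=R(w_{j+N})=Dw_{kj+r+kN}=DS^k w_{kj+r}. \qedhere
\]
\end{proof}

\section{Birational maps that are semiconjugate to an iterate} \label{sec:regularization}

The result of this section does not involve sequences.

\begin{theorem} \label{t:regularization}
Let $L$ be a finitely generated field extension of $K$ and let $k \ge 2$.
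Let $S$ be a $K$-automorphism and $D$ a $K$-endomorphism of $L$ such that $SD=DS^k$.
Then $L$ is the function field of a smooth quasi-projective variety $U$ with an automorphism $\sigma$ such that $\sigma^*=S$.
\end{theorem}

If $D$ is bijective, then $S$ is conjugate to its own $k$-th power, so it has finite order or is distorted.
Regularization of distorted birational maps, and of groups with property FW, is studied in \cite{CC19,Cor20,LU21}.
From these works we take the idea of gluing all models into one scheme and of measuring, dimension by dimension, how far an open subset is from being invariant.
In our application $D$ is usually not bijective.

\begin{proof}
Call a smooth $K$-subalgebra $A \subseteq L$ with fraction field $L$ a \emph{chart}.
Identify the points of $\Spec A$ with their local rings, which are subrings of $L$, and let $\cX$ be the union of these sets over all charts.
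Two charts with a common local ring agree on a neighborhood of it.
So $\cX$ is a smooth irreducible scheme over $K$, in general neither separated nor quasi-compact.
The rule $O \mapsto S^{-1}(O)$ defines an automorphism $\sigma$ of $\cX$ with $\sigma^*=S$.

Let $W \subseteq \cX$ be the union of those $\Spec A$ for which $D$ induces an \'etale homomorphism $A' \to A$ from some chart $A'$.
This open set is nonempty, because $L/D(L)$ is finite and separable.
By faithful flatness of the maps of local rings, the morphism $\Spec A \to \Spec A'$ sends $O$ to $D^{-1}(O)$.
These morphisms therefore glue to an \'etale morphism $\rho \colon W \to \cX$.
From $SD=DS^k$ we get
\[
\sigma(W)=W \qquad\text{and}\qquad \rho\sigma=\sigma^k\rho.
\]

Call a nonempty quasi-compact open subset $U \subseteq \cX$ a \emph{model}, and let $\partial U$ be the symmetric difference $U \mathbin{\triangle} \sigma^{-1}U$.
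Models are noetherian, so nonempty open subsets and finite unions of models are models.
We claim that $\partial U=\emptyset$ for some model $U$.

Suppose not.
Define the dimension of a point to be the transcendence degree of its residue field over $K$.
The set $\partial U$ is constructible in $U \cup \sigma^{-1}U$.
So, if $i$ is the largest dimension of a point of $\partial U$, then the number $h \ge 1$ of its points of dimension $i$ is finite.
Choose $U$ such that $(i,h)$ is lexicographically minimal.
Since $\partial(U \cap W)=\partial U \cap W$, we may assume $U \subseteq W$.

\'Etale morphisms are open, so $V=\rho(U)$ is a model, and
\[
E = V \mathbin{\triangle} \sigma^{-k}V=\rho(U) \mathbin{\triangle} \rho(\sigma^{-1}U) \subseteq \rho(\partial U).
\]
They also preserve the dimension of points.
Thus $E$ has no points of dimension greater than $i$, and at most $h$ points of dimension $i$.
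For $z \in \cX$, let $\nu(z)$ be the number of $0 \le j<k$ with $\sigma^j z \in V$.
Then
\[
\nu(\sigma z)-\nu(z)=\mathbf 1_V(\sigma^k z)-\mathbf 1_V(z),
\]
which is $\pm 1$ on $E$ and $0$ elsewhere.
Since $k \ge 2$, the sets $V_t=\{\, z : \nu(z) \ge t \,\}$ are models for $t=1$,~$2$.
A point $z$ lies in $\partial V_t$ if and only if $\{\nu(z),\nu(\sigma z)\}=\{t-1,t\}$.
Hence $\partial V_1$ and $\partial V_2$ are disjoint subsets of $E$.
By minimality, each of them has at least $h$ points of dimension $i$.
This gives $2h \le h$, a contradiction, and the claim is proved.

We now have a $\sigma$-invariant model $U$, and it remains to shrink it.
The diagonal is open and dense in its closure in $U \times U$.
Its complement in that closure is invariant under $\sigma \times \sigma$, and is empty or of dimension less than $\dim U$.
Removing from $U$ the closure of the first projection of this complement leaves an invariant model that is separated.
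Finally, $\sigma$ permutes the maximal quasi-projective open subsets of this model.
By Theorem~\ref{t:benoist}, their intersection is a quasi-projective invariant model.
\end{proof}

\section{Finishing the proof} \label{sec:finish}

What is left is to show that the sequence follows a single orbit of $\sigma$, and to control the poles of the functions $\phi_a$.

\begin{proof}[Proof of Theorem~\ref{t:main}]
The coefficients and values occurring in the given recurrences generate a countable field, and we replace $K$ by the algebraic closure of that field.
This is harmless.
The representation \eqref{eq:main} is preserved when the algebraically closed field is extended.
A recurrence \eqref{eq:rec1} over $\overline K$ is defined over a finite extension of $K$, and it descends to $K$ on replacing denominators by their norms and expanding in a basis that contains $1$.
This descent preserves polynomial and linear recurrences.

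Let $w$, $L$, $N$, $H$, $S$, and $D$ be as in Proposition~\ref{p:field}, and let $U$ and $\sigma$ be as in Theorem~\ref{t:regularization}.
For $0 \le a<N$, let $\phi_a \in L$ be the first entry of $w_a$.

\smallskip
\emph{The orbit.}
Let $g(n)=(w(Nn),\dots,w(Nn+H))$, and let $X$ be the affine variety with generic point $(w_0,\dots,w_H)$.
Its function field is $L$, so $X$ and $U$ have a common dense open subset $U_0$.

The open set $U_1=\bigcup_{j \ge 1}\sigma^{-j}U_0$ satisfies $\sigma U_1=U_0 \cup U_1$.
The increasing chain of open sets $\sigma^j U_1$ is stationary, and so $\sigma U_1=U_1$ and $U_0 \subseteq U_1$.
By quasi-compactness there is a $B \ge 1$ such that every point of $U_0$ returns to $U_0$ after at most $B$ applications of $\sigma$.

Proposition~\ref{p:field}(2) gives an $n_0$ such that, for $n \ge n_0$ and $1 \le j \le B$, the pair $(g(n),g(n+j))$ lies in the closure in $X \times X$ of the graph of the rational map $\sigma^j \colon X \dashrightarrow X$.
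If $g(n) \in U_0$ and $\sigma^j(g(n)) \in U_0$, then this rational map is defined at $g(n)$, and therefore $g(n+j)=\sigma^j(g(n))$.
The same proposition shows that the points $g(n)$ with $n \ge n_0$ are dense in $X$.
So $g(n_1) \in U_0$ for some $n_1 \ge n_0$.
Put $y=\sigma^{-n_1}(g(n_1))$.
By induction on the successive returns to $U_0$,
\begin{equation} \label{eq:sync}
g(n)=\sigma^n(y) \qquad\text{for all $n \ge n_1$ with $\sigma^n(y) \in U_0$,}
\end{equation}
and the gaps between these $n$ are at most $B$.

Suppose that $b \in K[X]$ vanishes at all the points in \eqref{eq:sync}.
Then $\prod_{j=0}^{B-1} b(g(n+j))=0$ for all large $n$.
Proposition~\ref{p:field}(2) gives $\prod_{j=0}^{B-1} S^j b=0$ in $L$, so $b=0$.
Hence the forward orbit of $y$ is dense.
By Theorem~\ref{t:dml}, we have $\sigma^n(y) \in U_0$ for all large $n$.
Now \eqref{eq:sync} implies \eqref{eq:main}.

\smallskip
(1)
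Write $S(w_0,\dots,w_H)=\Psi(w_0,\dots,w_H)$ with a rational map $\Psi$ whose denominators do not vanish identically on $X$.
By Theorem~\ref{t:dml}, they vanish at only finitely many $g(n)$.
So $g(n+1)=\Psi(g(n))$ for all large $n$.

Let $\epsilon_a$ be the indicator function of $a+N\Z$, and let $h(n)=g(\lfloor n/N\rfloor)$ for $n \ge N$.
Then
\begin{equation} \label{eq:interlace}
h(n+1)=h(n)+\epsilon_{N-1}(n)\big(\Psi(h(n))-h(n)\big), \qquad f(n)=\sum_{a=0}^{N-1}\epsilon_a(n)\phi_a(h(n))
\end{equation}
for all large $n$, where the $\phi_a$ are coordinate functions.
Thus $(f,h,\epsilon_0,\dots,\epsilon_{N-1})$ is a $1$-state.

\smallskip
(2)
Let $v$ be a $k$-state with polynomial maps that contains $f$.
For $0 \le r<k^e$, each entry of $w(k^e n+r)$ has the form $f(k^{e'}n+r')$ with $0 \le r'<k^{e'}$.
Hence
\begin{equation} \label{eq:in-algebra}
\text{the entries of $D^e w_r$ lie in $L \cap K[v(\xi)]$ whenever $0 \le r<k^e$.}
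\end{equation}
Let $A \subseteq K_\xi$ be the $K$-algebra generated by $v(\xi)$ and the coordinate ring of a dense affine open subset of $U$.
After inverting one element of $A$, the morphism $\Spec A \to U$ is flat.
Its image $U'$ is open and dense, and by faithful flatness the elements of $L \cap A$ are regular on $U'$.
Let $m$ be the number of prime divisors of $U$ contained in $U \setminus U'$.
The functions in \eqref{eq:in-algebra} can have poles only along these $m$ divisors.

Suppose that some $\phi_a$ has a pole along a prime divisor $P$ whose $\sigma$-orbit is infinite.
Choose $e$ with $k^e \ge N(m+1)$, and let $\rho_e \colon U \dashrightarrow U$ be the rational map induced by $D^e$.
Then $\rho_e\sigma=\sigma^{k^e}\rho_e$.
So the dense open set $W_e$ on which $\rho_e$ is defined and \'etale is $\sigma$-invariant, and the open set $\rho_e(W_e)$ is $\sigma^{k^e}$-invariant.
The finitely many prime divisors in the complement of $\rho_e(W_e)$ therefore have finite $\sigma$-orbits.
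It follows that, for each $0 \le j \le m$, some prime divisor $P_j$ of $W_e$ maps dominantly to $\sigma^{-j}P$.
These $m+1$ divisors are distinct.
The first entry $\phi_a \circ \sigma^j$ of $w_{a+Nj}$ has a pole along $\sigma^{-j}P$, so the first entry of $D^e w_{a+Nj}$ has a pole along $P_j$.
As $a+Nj<k^e$, this contradicts the choice of $m$.

Thus all polar divisors of the $\phi_a$ have finite orbits.
The union of these orbits is a proper invariant closed subset of $U$.
It does not contain $y$, whose orbit is dense, and we remove it.
Since $U$ is smooth, the $\phi_a$ are now regular on $U$.

Let $\pi \colon \widetilde U \to U$ be as in Theorem~\ref{t:jouanolou}.
The pullback of this torsor along $\sigma\pi$ has a section, because $\widetilde U$ is affine.
So there is an endomorphism $\widetilde\sigma$ of $\widetilde U$ with $\pi\widetilde\sigma=\sigma\pi$.
Embed $\widetilde U$ as a closed subvariety of an affine space.
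Then $\widetilde\sigma$ and the functions $\phi_a \circ \pi$ are given by polynomials.
Apply \eqref{eq:interlace} to them, with the $\widetilde\sigma$-orbit of a point above $y$ in place of $g$.
This shows that $f$ is polynomially $1$-recursive.

\smallskip
(3)
If the maps of the $k$-state $v \in \cS^d$ are linear, then the functions in \eqref{eq:in-algebra} lie in the $K$-span of the $d$ entries of $v(\xi)$.
Since $D^e$ is injective and $e$ is arbitrary, the entries of all the $w_j$ span a $K$-vector space of dimension at most $d$.
It is stable under $S$.
If $\sum_i c_i Z^i$ is the characteristic polynomial of $S$ on this space, then Proposition~\ref{p:field}(2) gives $\sum_i c_i f(n+Ni)=0$ for all large $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:values}]
If $\phi_a$ is not constant, then each of its level sets lies in a proper closed subset of $U$, and Theorem~\ref{t:dml} applies.
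\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:factorial}]
Let $n_1$ be such that \eqref{eq:main} holds for $n \ge n_1$, and let $z=\sigma^{n_1}(y)$.
Spread $U$ and $\sigma$ out to a scheme $\mathcal U$ of finite type over a finitely generated subring $R \subseteq \overline K$ and an automorphism of $\mathcal U$.
Enlarging $R$, we may assume that $z \in \mathcal U'(R)$ for an open subscheme $\mathcal U'$ on which $\phi_0$ is regular.

All but finitely many primes $p$ lie in a maximal ideal $M$ of $R$.
The set $\mathcal U(R/M)$ is finite and $\sigma$ permutes it, so $\sigma^t(z) \equiv z \pmod M$ for some $t \ge 1$.
For all $j \ge 0$ we then have $\sigma^{jt}(z) \in \mathcal U'(R_M)$, and
\[
f\big(N(n_1+jt)\big) - f(Nn_1) \in MR_M \cap \Z = p\Z.
\]
Discarding the primes that divide $f(Nn_1)$ gives the first claim.

The sequences $n!$ and $\binom{2n}{n}$ are rationally $1$-recursive.
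For every prime $p$, their terms are divisible by $p$ on a set of density $1$; for the second sequence this follows from Kummer's theorem on carries.
The second claim thus follows from the first, with $l=1$.
\end{proof}

\begin{remark}
Not every sequence of the form \eqref{eq:main} is rationally $k$-recursive for some $k \ge 2$.
For example, an orbit of a H\'enon map can have exponentially growing logarithmic height, whereas a recurrence \eqref{eq:rec} over $\overline{\mathbb Q}$ allows only polynomial growth.
The automorphisms in our proof have a dense orbit and are semiconjugate to their $k$-th iterates.
We do not classify the automorphisms with these two properties.
\end{remark}

\end{document}
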